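\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\tp}{^{\top}}
\newcommand{\trace}{\operatorname{Tr}}
\newcommand{\Bad}{\operatorname{Bad}}
\newcommand{\vvec}{\operatorname{vec}}

\begin{document}

\title{Deterministic Restricted Isometries for Low-Rank Matrices\\
via Growth in $SL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A linear map is a restricted isometry of rank $r$ if it nearly preserves the
Frobenius norm of every $m\times n$ matrix of rank at most $r$. Recht, Fazel
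and Parrilo introduced this property to guarantee the success of nuclear norm
minimization, and it has become the standard hypothesis in low-rank recovery.
When $m\le n$, such a map needs at least $rn$ measurements. The known maps that
come close to this number are random.

In this paper, we give a deterministic polynomial-time construction. For every
$\epsilon>0$ there is a $c>0$ such that $O(rn\,m^{\epsilon})$ measurements
suffice, at every rank $r$, provided $m\le n^{c}$. This is within a factor
$O(m^\epsilon)$ of the minimum. For other shapes the construction gives a
weaker bound. In the square case it uses $O(rn^{2-c_0})$ measurements, where
$c_0>0$ is an absolute constant.

The proof replaces the random seed of a sketching matrix by fixed matrix
coefficients. Its main step is an explicit family of $N$ orthogonal matrices of
polynomial size that satisfies a Khintchine-type inequality, up to a factor
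$N^{\epsilon}$, for all matrix coefficients of a prescribed polynomial size at
once. We build this family by a recursion that improves its own exponent, using
Bourgain's incidence theorem for M\"obius transformations.
\end{abstract}

\noindent{\footnotesize {\bf Keywords.} rank, restricted isometry, nuclear
norm, explicit constructions, derandomization, Khintchine inequalities,
condensers.}

\section{Introduction}

Suppose that an unknown matrix $X\in\R^{m\times n}$ of small rank is observed
through a linear map $\cA:\R^{m\times n}\to\R^p$. We assume $m\le n$
throughout. The \emph{restricted isometry constant} $\delta_r(\cA)$ is the
least $\delta$ for which
\begin{equation}\label{eq:rip}
(1-\delta)\|X\|_F\le\|\cA(X)\|\le(1+\delta)\|X\|_F
\qquad\text{whenever }\operatorname{rank}(X)\le r .
\end{equation}
Recht, Fazel and Parrilo~\cite{RFP} proved that nuclear norm minimization
recovers every matrix of rank $r$ once $\delta_{5r}<1/10$. They also showed
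that several random ensembles meet this condition with $p=O(rn\log n)$, and
Cand\`es and Plan~\cite{CP} removed the logarithm. The same property has since
been found to imply optimal error bounds under noise~\cite{CP}, linear
convergence of projected gradient descent~\cite{JMD}, and the absence of
spurious local minima in factored formulations~\cite{BNS}.

Condition \eqref{eq:rip} is deterministic, but, as \cite{RFP} points out, it is
hard to check, and the examples given there are all random. One would like to
write down a map that is certain to satisfy it. The target is $p$ close to
$rn$. Indeed, the matrices supported on $r$ fixed rows form a subspace of
dimension $rn$, so $\delta_r<1$ forces $p\ge rn$.

Our main result, Theorem~\ref{thm:main}, nearly reaches this target for wide
matrices. For each $\epsilon>0$ there is a $c=c(\epsilon)>0$ such that, for any
fixed $\delta$, a map with $\delta_r\le\delta$ and
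\begin{equation}\label{eq:headline}
p=O\!\left(\frac{r\,mn}{\min(m,n^{c})^{1-\epsilon}}\right)
\end{equation}
can be computed deterministically in polynomial time. When $m\le n^c$ this is
$p=O(rn\,m^\epsilon)$. The bound is linear in $r$ and holds for all
$1\le r\le m$, with no incoherence assumption on $X$. For square matrices
\eqref{eq:headline} gives only $O(rn^{2-c_0})$, and we do not know how to make
that case nearly optimal. The result is asymptotic: the constants, including
$1/c$ and the degree of the running time, are very large.

Section~\ref{sec:dictionary} explains how fixed matrices can take over the role
of a random seed, and collects the standard tools. In Section~\ref{sec:rip} we
state the main theorem and reduce it to the construction of orthogonal matrices
$W_1,\dots,W_N$ for which all sums $\sum_iW_i\otimes X_i$ exhibit nearly
square-root cancellation. Section~\ref{sec:families} constructs these matrices
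and contains the main new idea. Section~\ref{sec:discussion} lists what remains
open.

\subsection{What was known without randomness?}

\paragraph{Sparse vectors}
The corresponding question for sparse vectors was posed by Tao~\cite{Tao}.
Coherence arguments handle sparsity of order $p^{1/2}$. Bourgain, Dilworth,
Ford, Konyagin and Kutzarova~\cite{BDFKK} were the first to pass this exponent,
and K\"ummerle and Mixon~\cite{KM} recently reached $p^{2/3-o(1)}$. These
results concern finitely many coordinate subspaces, whereas \eqref{eq:rip} must
hold for a continuum of row and column spaces.

\paragraph{Low-rank recovery by other means}
Forbes and Shpilka~\cite{FS} gave $O(rn)$ explicit measurements with an
algebraic decoder for exact data. Kech~\cite{Kech} gave explicit measurements
for recovering positive semidefinite matrices by semidefinite programming.
Sampling entries along an expander suffices for matrices that satisfy strong
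incoherence conditions~\cite{BJ}. None of these works establishes
\eqref{eq:rip} with a fixed $\delta<1$.

\paragraph{Rank one}
A map with $\delta_1=0$ is a real sums-of-squares composition formula. The
Hurwitz--Radon matrices give such formulas with $p=O(n+mn/\log n)$;
see~\cite{Shapiro}. Hrube\v{s}~\cite{Hrubes} found formulas of subquadratic
size over $\mathbb{C}$, but these preserve a complex quadratic form and not a
norm. In quantum information, the rank-one condition appears as randomization
of states in operator norm~\cite{HLSW}. We know of no published deterministic
construction with a nearly minimal number of measurements when $m$ and $n$ are
polynomially related, even for $r=1$.

\paragraph{Sources of the method}
The inequality behind our construction holds with constant $2$ for the
generators of a free group in its regular representation~\cite{HP}. Versions
for large random matrices, uniform in the coefficients, are due to
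Pisier~\cite{Pisier}. O'Donnell and Wu~\cite{OW} gave deterministic
finite-dimensional models of free generators when the number of generators is
fixed, and these were recently applied to quantum channels~\cite{ZZCW}. We need
the number of matrices and the size of the coefficients to be powers of the
dimension. The combination of incoherent bases with extractors comes from
Indyk~\cite{Indyk}; see also~\cite{FHS}. Iterating a sum-product estimate a
bounded number of times to condense a source comes
from~\cite{BKSSW,Raz,Zuck07}. Sketches with limited independence are
standard~\cite{CW}.

\section{From Random Seeds to Matrix Coefficients}\label{sec:dictionary}

A random sign matrix $\Pi$ with $O(r)$ rows, suitably scaled, nearly preserves
lengths on any \emph{fixed} $r$-dimensional subspace of $\R^m$. Hence
$X\mapsto\Pi X$ works for a fixed column space and uses $O(rn)$ measurements.
Each choice of $\Pi$ fails for some column spaces. We shall use all the members
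$\Pi_1,\dots,\Pi_N$ of a small sample space together, in a map
\[
X\longmapsto N^{-1/2}\sum_{i=1}^N\Pi_iXV_i\tp .
\]
If the $V_i$ were isometries with orthogonal ranges, the squared norm of the
output would be the average of $\|\Pi_iX\|_F^2$. But the output would then be
$N$ times too large. Our task is to obtain nearly the same effect while losing
only $N^\epsilon$. Table~\ref{tab:dictionary} summarizes the correspondence.

\begin{table}[ht]
\centering
\begin{tabular}{|c||c|c|}
\hline
 & {\bf randomized} & {\bf deterministic}\\ \hline
{\bf multipliers} & independent signs $\xi_i$ & orthogonal matrices $W_i$\\ \hline
{\bf sum} & $\sum_i\xi_iX_i$ & $\sum_iW_i\otimes X_i$\\ \hline
{\bf cancellation} & for each $(X_i)$, most seeds & for all $(X_i)$ of bounded size\\ \hline
{\bf measurements} & $\Pi_iX$, $i$ random & $N^{-1/2}\sum_i\Pi_iXV_i\tp$\\ \hline
\end{tabular}
\caption{\small Random objects and their deterministic substitutes.}
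\label{tab:dictionary}
\end{table}

\paragraph{Bounded families}
We write $\|\cdot\|$ for the operator norm of a matrix and the Euclidean norm
of a vector. All matrices are real unless another field is named. An
\emph{isometry} is a matrix $V$ with $V\tp V=I$. For a tuple $X=(X_i)$ of
matrices, put
\[
\nu(X):=\Big(\sum_i\|X_i\|^2\Big)^{1/2}.
\]

\begin{definition}
A family of orthogonal $D\times D$ matrices $W_1,\dots,W_N$ is
\emph{$\kappa$-bounded at level $d$} if
\begin{equation}\label{eq:bounded}
\Big\|\sum_iW_i\otimes X_i\Big\|\le\kappa\,\nu(X)
\qquad\text{for all }X_1,\dots,X_N\in\R^{d\times d}.
\end{equation}
\end{definition}

The property passes to subfamilies and to smaller levels, by inserting zeros.
Every family is $\sqrt N$-bounded. If $d\ge D$ nothing better is possible, as
the choice $X_i=W_i$ shows. A useful family must therefore be larger than its
coefficients. This will dictate the order of the tensor factors in
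Section~\ref{sec:families}.

\paragraph{Limited independence}
By evaluating a random polynomial of degree less than $q$ over a field of
characteristic two, one generates $N$ uniform and $q$-wise independent elements
of $\{0,1\}^h$ from a seed of $q\max(h,\lceil\log_2N\rceil)$ bits. In
particular, there is a sample space for $N$ signs, $q$-wise independent, whose
size lies between $N^q$ and $(2N)^q$. We need two moment estimates.

\begin{lemma}\label{lem:moment}
Let $q\ge2$ be even. Let $Y_1,\dots,Y_N$ be $q$-wise independent random
$d\times d$ matrices with $\E Y_i=0$ and $\|Y_i\|\le a_i$. Then
\[
\E\Big\|\sum_iY_i\Big\|^q\le d\,q^q\Big(\sum_ia_i^2\Big)^{q/2}.
\]
\end{lemma}

\begin{proof}
With $Y=\sum_iY_i$, we have $\|Y\|^q\le\trace\,(YY\tp)^{q/2}$. Expand the
trace as a sum over $(i_1,\dots,i_q)$. A term in which some index occurs exactly
once has mean zero. Every other term is at most $d\,a_{i_1}\cdots a_{i_q}$.
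Group these terms by the partition of $\{1,\dots,q\}$ into positions with equal
indices. There are at most $q^q$ partitions, and a block of size $s\ge2$
contributes a factor of at most $\sum_ia_i^s\le(\sum_ia_i^2)^{s/2}$.
\end{proof}

\begin{lemma}\label{lem:sketch}
Let $q\ge2$ be even, and let $\Pi$ be an $r\times m$ matrix whose entries are
$q$-wise independent and uniform on $\{\pm r^{-1/2}\}$. Then
$\E\,\Pi\tp\Pi=I_m$. Moreover, every isometry $U\in\R^{m\times r}$ satisfies
$\E\|\Pi U\|^2\le K_q\,r^{2/q}$, where $K_q$ depends only on $q$.
\end{lemma}

\begin{proof}
The first claim follows from pairwise independence. Let $\Pi_0$ have fully
independent entries with the same distribution. For unit vectors $x,y\in\R^r$,
Hoeffding's inequality gives $\Prob(y\tp\Pi_0Ux>t)\le e^{-rt^2/2}$. Let $x$ and
$y$ range over a $1/4$-net of the sphere with at most $9^r$ points. We obtain
$\Prob(\|\Pi_0U\|>2t)\le(81e^{-t^2/2})^r$, so $\E\|\Pi_0U\|^q$ is bounded in
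terms of $q$ alone. The function $\trace\,(\Pi UU\tp\Pi\tp)^{q/2}$ is a
polynomial of degree $q$ in the entries of $\Pi$. Hence
\[
\E\|\Pi U\|^q\le\E\trace\,(\Pi UU\tp\Pi\tp)^{q/2}
=\E\trace\,(\Pi_0UU\tp\Pi_0\tp)^{q/2}\le r\,\E\|\Pi_0U\|^q ,
\]
and Jensen's inequality finishes the proof.
\end{proof}

\paragraph{Incoherent bases}
Let $Q$ be a power of two and let $J\le Q$. Choose distinct
$\omega_1,\dots,\omega_J\in\F_Q$, and let $\operatorname{tr}:\F_Q\to\F_2$ be
the field trace. Define $Q^2\times Q^2$ matrices, indexed by $\F_Q^2$, by
\[
H_j\big((x,y),(u,v)\big):=Q^{-1}(-1)^{\operatorname{tr}(\omega_jxy+ux+vy)} .
\]
These are standard mutually unbiased bases. They satisfy the following
uncertainty principle.

\begin{lemma}\label{lem:bases}
The $H_j$ are orthogonal matrices. If $P$ is the projection onto a set $B$ of
coordinates and $J|B|\le Q$, then $\|\sum_{j}H_jPH_j\tp\|\le2$.
\end{lemma}

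\begin{proof}
An entry of $H_j\tp H_l$ has the form
$Q^{-2}\sum_{x,y}(-1)^{\operatorname{tr}((\omega_j+\omega_l)xy+ux+vy)}$. For
$j=l$ these entries form the identity matrix. For $j\ne l$ the sum over $x$
vanishes except at one value of $y$, so the entry is $\pm1/Q$. The norm in
question is that of the Gram matrix of $J|B|$ unit vectors with inner products
at most $1/Q$ in absolute value. By Gershgorin's theorem it is at most
$1+J|B|/Q$.
\end{proof}

\paragraph{Extractors}
A function $F:\{0,1\}^u\times\{0,1\}^v\to\{0,1\}^b$ is an
\emph{$(h,\beta)$-extractor} if $F(Z,Y)$ is within total variation distance
$\beta$ of uniform whenever $Z$ takes no value with probability above $2^{-h}$
and $Y$ is uniform and independent of $Z$. Guruswami, Umans and
Vadhan~\cite[Theorem~1.5]{GUV} construct such functions, computable in
polynomial time, for all $u$, $h$ and $\beta$, with $b\ge h/2$ and
$v=O(\log u+\log(1/\beta))$. We use them as samplers, following~\cite{Zuck97}.

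\begin{lemma}\label{lem:sampler}
There is an absolute constant $C_1$ with the following property. For integers
$b\ge1$ and $\Lambda\ge2$ there is a polynomial-time computable
$F:\{0,1\}^{8b}\times\{0,1\}^v\to\{0,1\}^b$, with $2^v\le(8b\Lambda)^{C_1}$,
such that for every $B\subset\{0,1\}^b$ of density at most $1/\Lambda$, fewer
than $2^{2b}$ strings $z$ satisfy $\Prob_y(F(z,y)\in B)>2/\Lambda$.
\end{lemma}

\begin{proof}
Take a $(2b,1/\Lambda)$-extractor and keep $b$ output bits. If there were
$2^{2b}$ such strings, the uniform distribution on them would contradict the
extractor property.
\end{proof}

\section{Restricted Isometry and Recovery without Randomness}\label{sec:rip}

We can now state the main theorem. From here on, an algorithm may depend on the
fixed exponents $\epsilon$, $\gamma$ and $K$. So may the degree of its running
time and the constants in $O(\cdot)$.

\begin{theorem}\label{thm:main}
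There is an absolute constant $C_0$ such that the following holds. For every
$0<\epsilon<1$ there are constants $c,C>0$ and a deterministic polynomial-time
algorithm which, given integers $1\le r\le m\le n$ and $k\ge1$, outputs a
linear map $\cA:\R^{m\times n}\to\R^p$ with
\[
\delta_r(\cA)\le\frac1k,\qquad
p\le C\,k^{C_0}\,\frac{r\,mn}{\min(m,n^c)^{1-\epsilon}} .
\]
In particular, $p\le Ck^{C_0}rn\,m^{\epsilon}$ whenever $m\le n^c$.
\end{theorem}

Polynomial time here means polynomial in $n$ and $\log k$. The output is exact:
the matrix of $\cA$ is a rational matrix divided by the square root of an
integer. Taking $\epsilon=1/2$ and $m=n$ gives the bound $O(rn^{2-c_0})$
mentioned in the introduction.

\begin{corollary}\label{cor:recovery}
Let $\epsilon$ and $c$ be as above, and let $r\le m\le\min(n,n^c)$. One can
compute deterministically, in polynomial time, a map $\cA$ with
$O(rn\,m^\epsilon)$ measurements such that every $X_0\in\R^{m\times n}$ of rank
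at most $r$ is the unique matrix of least nuclear norm satisfying
$\cA(X)=\cA(X_0)$.
\end{corollary}

\begin{proof}
If $5r>m$, measure all entries. Otherwise apply Theorem~\ref{thm:main} with
rank $5r$ and $k=11$. By \cite[Theorem~3.3]{RFP}, the conclusion holds for
every map with $\delta_{5r}<1/10$.
\end{proof}

The same argument derandomizes any other guarantee whose only hypothesis on
$\cA$ is a constant bound on $\delta_{O(r)}$.

To prove Theorem~\ref{thm:main}, we must measure how far the ranges of some
isometries are from being orthogonal. For isometries $V=(V_1,\dots,V_N)$ of a
common size and $d\times d$ matrices $T=(T_1,\dots,T_N)$, define the
\emph{defect}
\[
\Delta(V,T):=\sum_{i\ne j}V_i\tp V_j\otimes T_i\tp T_j .
\]
It is a symmetric matrix, and $G=\sum_iV_i\otimes T_i$ satisfies
\begin{equation}\label{eq:gram}
G\tp G=I\otimes\sum_iT_i\tp T_i+\Delta(V,T).
\end{equation}

\begin{theorem}\label{thm:isometries}
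There is an absolute constant $C_0\ge1$ such that, for every $\epsilon>0$, the
following holds. Given $N\ge2$ and $k\ge1$, one can compute deterministically,
in time polynomial in $N$ and $k$, isometries $V_1,\dots,V_N\in\R^{RD\times D}$
with $R=O(k^{C_0}N^\epsilon)$ and
\[
\|\Delta(V,T)\|\le\nu(T)^2/k
\qquad\text{for all }d\le N\text{ and }T_1,\dots,T_N\in\R^{d\times d}.
\]
The matrices $\sqrt R\,V_i$ are rational.
\end{theorem}

The proof starts from Theorem~\ref{thm:bounded}, which is proved independently
in the next section. It provides, for every $\gamma>0$, a family of $N$ rational
orthogonal matrices that is $O(N^\gamma)$-bounded at level $N$ and is computable
in polynomial time.

We shall apply three operations to families of isometries, one index $i$ at a
time. \emph{Stacking} $s$ families places their $i$th members on top of one
another and divides by $\sqrt s$. This averages the defects. A \emph{direct
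sum} of families has the direct sum of the defects. Finally, replacing each
$V_i$ by $V_iO\tp$, with $O$ orthogonal, conjugates the defect by $O\otimes I$.
Only stacking changes the ratio of rows to columns.

\begin{proof}[Proof of Theorem~\ref{thm:isometries}]
Put $C_0=5+2C_1$ and fix a rational $\gamma>0$ with $2\gamma C_0\le\epsilon$.
Let $W_1,\dots,W_N$ be the family of Theorem~\ref{thm:bounded}. It has size
$D_0=N^{O(1)}$ and is $\kappa$-bounded at level $N$, where we may take
$N^\gamma\le\kappa=O(N^\gamma)$. Choose an even constant $q$ with
$D_0N\le N^{\gamma(q-2)}$ for all $N\ge2$. Then choose an integer $\Lambda$ with
\[
\Lambda\ge\max(q^2,\,8k\kappa^2),\qquad\Lambda=O(kN^{2\gamma}).
\]
The construction below does not depend on $T$. For its analysis, fix $T$ with
$\nu(T)=1$.

First, let $\xi_1,\dots,\xi_N$ be pairwise independent signs, generated from
$O(\log N)$ bits. The defect of the family $(\xi_iW_i)$ has mean zero. By
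\eqref{eq:gram} and \eqref{eq:bounded}, it is the difference of two positive
semidefinite matrices of norm at most $\kappa^2$. So its norm is at most
$\kappa^2$.

Second, stack $\Lambda^4$ such families, with $q$-wise independent seeds. The
result $V(s)$ depends on a seed $s\in\{0,1\}^b$, where $2^b\ge\Lambda$ and
$b=O(\log(Nk))$. Its defect has norm at most $\kappa^2$. By
Lemma~\ref{lem:moment} and Markov's inequality,
\[
\Prob_s\Big(\|\Delta(V(s),T)\|>\frac1{4k}\Big)
\le D_0N\,q^q\Big(\frac{4k\kappa^2}{\Lambda^2}\Big)^q
\le D_0N\Lambda^{-q/2}\le\frac1\Lambda .
\]

Third, take $F$ from Lemma~\ref{lem:sampler}. For $z\in\{0,1\}^{8b}$, let
$\widetilde V(z)$ be the stack of the $2^v$ families $V(F(z,y))$. Its defect
$\Delta_z$ has norm at most $\kappa^2$. For $z$ outside a set $B$ of fewer than
$2^{2b}$ strings,
\[
\|\Delta_z\|\le\frac1{4k}+\frac{2\kappa^2}{\Lambda}\le\frac1{2k}.
\]

Last, put $Q=2^{4b}$ and identify $\{0,1\}^{8b}$ with $\F_Q^2$. Let $V$ be the
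stack of the $\Lambda$ families whose $i$th members are
\[
\Big(\bigoplus_z\widetilde V_i(z)\Big)(H_j\tp\otimes I_{D_0}),
\qquad j=1,\dots,\Lambda .
\]
Then
\[
\Delta(V,T)=\frac1\Lambda\sum_{j=1}^\Lambda
(H_j\otimes I)\Big(\bigoplus_z\Delta_z\Big)(H_j\tp\otimes I).
\]
If $P$ projects onto the coordinates in $B$, then
$\pm\bigoplus_z\Delta_z\preceq\frac1{2k}I+\kappa^2P\otimes I$. Since
$\Lambda|B|\le Q$, Lemma~\ref{lem:bases} gives
\[
\|\Delta(V,T)\|\le\frac1{2k}+\frac{2\kappa^2}{\Lambda}\le\frac1k .
\]
The number of columns is $D=2^{8b}D_0=(Nk)^{O(1)}$. Since $b=O(\Lambda)$, the
ratio of rows to columns is
$R=\Lambda^4\cdot2^v\cdot\Lambda=O(\Lambda^{C_0})=O(k^{C_0}N^\epsilon)$. Each
step takes polynomial time, and the only irrational factor is $R^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first treat a single block with $h$ rows, where $h\ge\max(2,r,k)$. Fix an
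even $q\ge4C_0/\epsilon$. Let $\Pi_1,\dots,\Pi_N\in\R^{r\times h}$ list the
sample space of Lemma~\ref{lem:sketch}, so that $(rh)^q\le N\le(2h^2)^q$. Choose
an integer $k_1\ge kK_qh^{2/q}$ with $k_1=O(kh^{2/q})$. Apply
Theorem~\ref{thm:isometries} to $N$ and $k_1$, with exponent $\epsilon/(4q)$.
This gives isometries $V_i\in\R^{RD\times D}$ with
\[
R=O\big(k^{C_0}h^{2C_0/q}h^{\epsilon/2}\big)=O(k^{C_0}h^\epsilon),
\qquad D\le h^{a},
\]
where the positive integer $a$ depends only on $\epsilon$. Define
\[
\cA_0:\R^{h\times D}\to\R^{r\times RD},\qquad
\cA_0(X):=N^{-1/2}\sum_{i=1}^N\Pi_iXV_i\tp .
\]

Let $X$ have rank at most $r$. Write $X=UY$, where $U\in\R^{h\times r}$ is an
isometry, so that $\|Y\|_F=\|X\|_F$. Put $T_i=N^{-1/2}\Pi_iU$. These matrices
have size $r\le N$, and Lemma~\ref{lem:sketch} gives
\[
\sum_iT_i\tp T_i=I_r,\qquad\nu(T)^2\le K_qh^{2/q}.
\]
Stacking columns, we have $\vvec\cA_0(X)=(\sum_iV_i\otimes T_i)\vvec Y$. It
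follows from \eqref{eq:gram} that
\begin{equation}\label{eq:squared}
\big|\,\|\cA_0(X)\|_F^2-\|X\|_F^2\,\big|
\le\|\Delta(V,T)\|\,\|X\|_F^2\le\frac1k\|X\|_F^2 .
\end{equation}

Now consider general $m$ and $n$. Put $c=1/a$, $\mu=\min(m,n^c)$ and
$h=\lfloor\mu\rfloor\ge\mu/2$. If $h<\max(2,r,k)$, then $h\le rk$, and measuring
all $mn\le2rk\,mn/\mu$ entries meets the bound. Otherwise, note that $h\le m$
and $D\le h^a\le n$. Pad $X$ with zeros, cut it into at most $(2m/h)(2n/D)$
blocks of size $h\times D$, and apply $\cA_0$ to each block. No block has larger
rank than $X$. Summing \eqref{eq:squared} over the blocks and taking square
roots gives $\delta_r(\cA)\le1/k$. The number of measurements is at most
\[
\frac{4mn}{hD}\cdot rRD=O\Big(k^{C_0}\frac{r\,mn}{\mu^{1-\epsilon}}\Big).
\qedhere
\]
\end{proof}

\section{Bounded Families of Orthogonal Matrices}\label{sec:families}

It remains to construct the families on which the previous section rests. Call
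an exponent $\gamma>0$ \emph{attainable} if, for every fixed integer $K\ge1$,
there is a deterministic algorithm that takes $N$ as input and, in time
polynomial in $N$, outputs $N$ rational orthogonal matrices that are
$O(N^\gamma)$-bounded at level $N^K$. The size of these matrices is then
polynomial in $N$.

\begin{theorem}\label{thm:bounded}
Every $\gamma>0$ is attainable.
\end{theorem}

The scalars $W_i=1$ attain $\gamma=1/2$, and we shall show that any attainable
exponent can be lowered. Random signs have a very small exponent, but for each
coefficient tuple some seeds fail. We first make these seeds so rare that
Lemma~\ref{lem:bases} applies to them, and then remove the seed. Each of these
steps needs a long auxiliary index $j$. The key point is that $j$ can label
\emph{new members of the family}. We attach to it a family with the exponent
already attained. The final exponent is then a weighted mean of the old
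exponent and the small one, which is an improvement however long the auxiliary
indices are.

\begin{definition}
A \emph{seeded family} assigns orthogonal $D\times D$ matrices $W_i(s)$ to each
$s$ in a finite set $\Omega$. It has \emph{parameters $(g,w,\alpha)$ at level
$d$} if, for every tuple $X$ of $d\times d$ matrices, there is a set
$\Bad(X)\subset\Omega$ of size at most $|\Omega|^\alpha$ such that
\[
\Big\|\sum_iW_i(s)\otimes X_i\Big\|\le
\begin{cases}
g\,\nu(X)&\text{for }s\notin\Bad(X),\\
w\,\nu(X)&\text{for all }s\in\Omega .
\end{cases}
\]
\end{definition}

We shall lower $\alpha$ by using a M\"obius transformation as the new seed and
its values as the old seeds. For a prime $\ell$, the group $PGL_2(\F_\ell)$ has
order $\ell^3-\ell$ and acts on the projective line
$\PP^1(\F_\ell)=\F_\ell\cup\{\infty\}$. An element is determined by the images
of three distinct points. So at most $|B|^3$ elements send three given points
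into a set $B$. We need a power saving for four points. It follows from a
theorem of Bourgain, which rests on growth and expansion in
$SL_2(\F_\ell)$~\cite{Helfgott,BG}.

\begin{theorem}[{\cite[Proposition~1]{Bourgain}}]\label{thm:bourgain}
For every $\beta>0$ there is a $\rho>0$ such that the following holds. Let
$\ell$ be a large prime, and let $A\subset\F_\ell$ and $S\subset SL_2(\F_\ell)$.
Suppose that $|A|$ is sufficiently large, that $|A|<\ell^{1-\beta}$ and
$|A|<|S|^2$, and that $|S\cap gH|<|S|^{1-\beta}$ for every coset $gH$ of every
proper subgroup $H$ of $SL_2(\F_\ell)$. Then
\[
\big|\{(x,y,g)\in A\times A\times S:\ g(x)=y\}\big|<|A|^{1-\rho}|S| .
\]
\end{theorem}

\begin{lemma}\label{lem:four}
For every $0<\eta<1$ there are $0<\sigma<1$ and $b_0$ with the following
property. Let $\ell$ be a prime and let $b_0\le b\le\ell^{1-\eta}$. If
$B\subset\PP^1(\F_\ell)$ has at most $b$ elements and $j_1,\dots,j_4$ are
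distinct points of $\PP^1(\F_\ell)$, then
\[
\big|\{z\in PGL_2(\F_\ell):\ z(j_1),\dots,z(j_4)\in B\}\big|\le b^{3-\sigma}.
\]
\end{lemma}

\begin{proof}
Enlarge $B$ to have exactly $N=\lfloor b\rfloor$ elements. The count does not
change when $B$ is moved by a M\"obius transformation, so we may assume that
$\infty\notin B$.

Regard points as lines in $\F_\ell^2$. There is a
$\lambda\in\F_\ell\setminus\{0,1\}$ such that the matrix with eigenvalue $1$ on
$j_1$ and eigenvalue $\lambda$ on $j_2$ sends $j_3$ to $j_4$. For distinct
$u,v\in B$, let $g_{u,v}$ be the matrix with eigenvalue $1$ on $u$ and $\lambda$
on $v$. These $N(N-1)$ matrices are distinct. If $z$ sends $(j_1,j_2,j_3,j_4)$
to $(u,v,x,y)\in B^4$, then conjugation by $z$ shows that $g_{u,v}(x)=y$.
Moreover, $z$ is determined by $(u,v,x)$. Put
\[
\tau=\operatorname{diag}(\lambda^{-1},1),\qquad
S=\{\tau g_{u,v}\}\subset SL_2(\F_\ell),\qquad
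A=B\cup\tau(B)\subset\F_\ell .
\]
Our count is at most the number of triples in Theorem~\ref{thm:bourgain}.

We check its hypotheses with $\beta=\min(\eta/2,1/4)$. The conditions on sizes
hold when $b_0$ is large, because $N\le|A|\le2N$ and $|S|=N(N-1)$. Let $H$ be a
proper subgroup. By Dickson's classification (see \cite[II.8.27]{Huppert}),
either $|H|\le120$, or $H$ lies in a Borel subgroup or in the normalizer of a
torus. In the last two cases $H$ has an orbit of size at most two on
$\PP^1(\F_{\ell^2})$. If $x$ is a point of this orbit, the elements of
$\tau^{-1}gH$ send $x$ to at most two points.

So fix $x,y\in\PP^1(\F_{\ell^2})$, and count the pairs $(u,v)$ with
$g_{u,v}(x)=y$. If $x=y$, then $x\in\{u,v\}$, which leaves at most $2N$ pairs.
If $x\ne y$, then $u,v,x,y$ are distinct and their cross-ratio is determined by
$\lambda$. Then $u$ determines $v$, which leaves at most $N$ pairs. Hence
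$|S\cap gH|\le\max(120,4N)<|S|^{3/4}$ for large $N$.

We may assume that $\rho\le1$. Theorem~\ref{thm:bourgain} bounds the count by
$(2N)^{1-\rho}N^2$, which is at most $b^{3-\rho/2}$ when $b_0$ is large.
\end{proof}

The next lemma makes bad seeds rarer. It is essential that
Lemma~\ref{lem:four} holds for \emph{every} choice of four points: for a
typical new seed, at most three of the $J$ old seeds will be bad.

\begin{lemma}\label{lem:condense}
Let $\eta,\sigma,b_0$ be as in Lemma~\ref{lem:four}, and put
$\theta=\min(\eta,\sigma/56)$. Let $(W_i(s))_{s\in\Omega}$ be a seeded family of
$D\times D$ matrices with parameters $(g,w,\alpha)$ at level $d$. Let
$V_1,\dots,V_J$ be $\kappa$-bounded at level $dD$. Suppose that
\[
\tfrac14\le\alpha\le1-2\eta,\qquad3J\le|\Omega|^\theta,\qquad|\Omega|\ge b_0^4 .
\]
Then one can compute in polynomial time a seeded family indexed by the pairs
$(i,j)$, with between $|\Omega|^3$ and $8|\Omega|^3$ seeds, whose parameters at
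level $d$ are
\[
\big(\kappa g+\sqrt3\,w,\ \ \kappa w,\ \ \alpha-\sigma/24\big).
\]
\end{lemma}

\begin{proof}
Choose a prime $\ell$ with $|\Omega|<\ell\le2|\Omega|$, and a map
$\phi:\PP^1(\F_\ell)\to\Omega$ whose fibers have at most three elements. Regard
$1,\dots,J$ as distinct points of $\F_\ell$. The new seed set is
$Z=PGL_2(\F_\ell)$, whose size is as claimed. Define
\[
\widehat W_{ij}(z):=V_j\otimes W_i\big(\phi(z(j))\big).
\]
Given $X=(X_{ij})$, write $X^j=(X_{ij})_i$, so that
$\sum_j\nu(X^j)^2=\nu(X)^2$. Then
\[
\sum_{i,j}\widehat W_{ij}(z)\otimes X_{ij}=\sum_jV_j\otimes Y_j,
\qquad Y_j:=\sum_iW_i\big(\phi(z(j))\big)\otimes X_{ij}.
\]
Each $Y_j$ has size $dD$ and norm at most $w\,\nu(X^j)$. So the sum has norm at
most $\kappa w\,\nu(X)$ for every $z$.

Let $B=\phi^{-1}(\bigcup_j\Bad(X^j))$. Call $z$ bad if $z(j)\in B$ for at least
four values of $j$. Suppose that $z$ is not bad. By \eqref{eq:bounded}, the
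terms with $z(j)\notin B$ add up to a matrix of norm at most
$\kappa g\,\nu(X)$. There are at most three other terms, and by the triangle
and Cauchy--Schwarz inequalities they contribute at most $\sqrt3\,w\,\nu(X)$.

It remains to count the bad $z$. We have
$|B|\le3J|\Omega|^\alpha\le b:=|\Omega|^{\alpha+\theta}$, and
$b_0\le b\le\ell^{1-\eta}$. By Lemma~\ref{lem:four} and a union bound over the
sets of four indices, the number of bad $z$ is at most
\[
J^4b^{3-\sigma}\le|\Omega|^{3\alpha+7\theta-\sigma/4}
\le|\Omega|^{3\alpha-\sigma/8}\le|Z|^{\alpha-\sigma/24}.
\qedhere
\]
\end{proof}

Once the bad seeds are far fewer than $|\Omega|^{1/2}$, the seed can be removed.
We place all seeds in a direct sum and rotate it by a different incoherent basis
for each $j$.

\begin{lemma}\label{lem:remove}
Let $(W_i(s))_{s\in\Omega}$ be a seeded family of $D\times D$ matrices with
parameters $(g,w,1/4)$ at level $d$. Let $V_1,\dots,V_J$ be $\kappa$-bounded at
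level $4|\Omega|dD$, where $4J^2\le|\Omega|^{1/4}$. Then one can compute in
polynomial time a family indexed by the pairs $(i,j)$ that is
$(\kappa g+\sqrt2\,w)$-bounded at level $d$.
\end{lemma}

\begin{proof}
Let $Q$ be the power of two with $|\Omega|\le Q^2<4|\Omega|$. Choose a map
$\phi:\F_Q^2\to\Omega$ whose fibers have at most four elements. Define the
orthogonal matrices
\[
\widehat W_{ij}:=V_j\otimes
\Big((H_j\otimes I_D)\bigoplus_{z\in\F_Q^2}W_i(\phi(z))\Big).
\]
For $X=(X_{ij})$, with $X^j$ as before, we have
\[
\sum_{i,j}\widehat W_{ij}\otimes X_{ij}
=\sum_jV_j\otimes\big((H_j\otimes I)Y_j\big),
\qquad Y_j:=\bigoplus_z\sum_iW_i(\phi(z))\otimes X_{ij}.
\]
Let $P$ project onto the coordinates in $B=\phi^{-1}(\bigcup_j\Bad(X^j))$. Then
$J|B|\le4J^2|\Omega|^{1/4}\le Q$. Split the sum by writing $H_j=H_j(I-P)+H_jP$.

The matrix $Y_j$ is block diagonal, so $(H_j(I-P)\otimes I)Y_j$ has norm at most
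$g\,\nu(X^j)$. Its size is at most $4|\Omega|dD$. The first part of the sum
therefore has norm at most $\kappa g\,\nu(X)$.

The second part is $\sum_j(V_j\otimes H_jP\otimes I)(I\otimes Y_j)$, the product
of a block row and a block column. Since $V_jV_j\tp=I$, the row has norm
$\|\sum_jH_jPH_j\tp\|^{1/2}$, which is at most $\sqrt2$ by
Lemma~\ref{lem:bases}. The column has norm at most
$(\sum_j\|Y_j\|^2)^{1/2}\le w\,\nu(X)$.
\end{proof}

We now combine the two lemmas. The number of times we apply
Lemma~\ref{lem:condense} will not depend on the level exponent $K$. This is what
makes the gain in $\gamma$ the same at all polynomial levels.

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Fix $0<\gamma_0<1/2$. Put $\eta=\gamma_0/16$, take $\sigma$, $b_0$ and $\theta$
as in Lemma~\ref{lem:condense}, and set
\[
t=\lceil24/\sigma\rceil,\qquad a=\lceil1/\gamma_0\rceil,\qquad
L=1+a(t+1),\qquad\zeta=\frac{\gamma_0}{2L}.
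\]
These numbers depend only on $\gamma_0$. We show that if
$\gamma\in[\gamma_0,1/2]$ is attainable, then so is $\gamma-\zeta$. Starting
from $1/2$, a bounded number of such steps reaches an exponent below
$\gamma_0$, and the theorem follows.

Fix $K$, and let $N$ be the input. Put
\[
M=\lceil N^{1/L}\rceil,\qquad J=M^a,\qquad d=M^{LK}\ge N^K .
\]
Fix an even constant $q\ge\max(8LK/\gamma_0,\,(a+1)/\theta)$. We may assume that
$M$ exceeds any given constant, since for bounded $N$ the scalars $W_i=1$ will
do.

We begin with $M$ signs $\xi_i(s)$, $q$-wise independent on a seed set
$\Omega_0$ with $M^q\le|\Omega_0|\le M^{2q}$. Let $X$ be a tuple of $d\times d$
matrices with $\nu(X)=1$. Both $d$ and $q^q$ are at most $M^{\gamma_0q/8}$, so
Lemma~\ref{lem:moment} gives
\[
\Prob_s\Big(\Big\|\sum_i\xi_i(s)X_i\Big\|>M^{\gamma_0/2}\Big)
\le d\,q^qM^{-\gamma_0q/2}\le M^{-\gamma_0q/4}\le|\Omega_0|^{-2\eta}.
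\]
Thus the signs form a seeded family of $1\times1$ matrices with parameters
$(M^{\gamma_0/2},\sqrt M,1-2\eta)$ at level $d$.

Apply Lemma~\ref{lem:condense} $t$ times. If the third parameter falls below
$1/4$, replace it by $1/4$, which only weakens the assertion. After $t$ steps it
equals $1/4$, and we apply Lemma~\ref{lem:remove}. The conditions on the size of
the seed set hold throughout. Indeed, the seed sets only grow,
$3J\le M^{a+1}\le|\Omega_0|^\theta$, and $\theta\le1/32$.

Each of these $t+1$ steps calls for a family $V_1,\dots,V_J$, at a level
determined by the preceding steps. By induction on the step, all matrix sizes and
seed sets are $M^{O(1)}$, so this level is at most a fixed power of $J$. Since
$\gamma$ is attainable, each such family can be computed in polynomial time. As
there are boundedly many steps, we may use one bound $\kappa$ for all of them,
with
\[
M\le J^\gamma\le\kappa=O(J^\gamma).
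\]
The whole construction runs in polynomial time, and all entries remain
rational.

At the start, $w\le\sqrt M\,g$. While this holds, we have
$\sqrt3\,w\le\kappa g$, so a condensing step may be taken to replace $(g,w)$ by
$(2\kappa g,\kappa w)$. This preserves the inequality. The last step likewise
yields the bound $2\kappa g$. We end with $MJ^{t+1}=M^L\ge N$ orthogonal
matrices, which are bounded at level $d$ with constant
\[
(2\kappa)^{t+1}M^{\gamma_0/2}
=O\big(M^{\gamma(L-1)+\gamma_0/2}\big)
=O\big(M^{\gamma L-\gamma_0/2}\big)=O\big(N^{\gamma-\zeta}\big).
\]
Here we used $\gamma\ge\gamma_0$ and $M^L\le2^LN$. Keeping $N$ of these matrices
shows that $\gamma-\zeta$ is attainable.
\end{proof}

\section{Discussion and open directions}\label{sec:discussion}

For matrices of sufficiently large polynomial aspect ratio, the random
ensembles of~\cite{RFP} can be replaced by deterministic maps at the cost of an
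arbitrarily small power of the shorter side. We close with the limits of the
method and one further consequence.

\paragraph{Square matrices}
The most important remaining case is $m=n$ with $p=rn^{1+o(1)}$. In our
construction the long side of the matrix holds the seeds. Each family $V_j$ must
be larger than everything built before it, so the dimension is raised to a power
at every step. Better bookkeeping could improve $c(\epsilon)$, but reaching
$c=1$ appears to require a way of reusing the same coordinates in different
steps.

\paragraph{Overhead and accuracy}
Gaussian maps achieve $\delta_r\le\delta$ with $O(\delta^{-2}rn)$ measurements.
We lose a factor $m^\epsilon$ and have $\delta^{-C_0}$ in place of
$\delta^{-2}$. A natural first step is to ask whether the factor $N^\gamma$ in
Theorem~\ref{thm:bounded} can be made polylogarithmic while the matrices keep
polynomial size.

\paragraph{Tensors of small injective norm}
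The injective norm of an $N\times D\times D$ tensor is the maximum of its
trilinear form on unit vectors. It is at least the length of each of the $ND$
fibers in the last direction, and hence at least $(ND)^{-1/2}$ times the
Frobenius norm. The tensor with slices $W_1,\dots,W_N$ from
Theorem~\ref{thm:bounded} has Frobenius norm $\sqrt{ND}$ and injective norm
$O(N^\gamma)$. It is thus explicit and within $O(N^\gamma)$ of extremal, with
$D=N^{O(1)}$. To achieve this with $D=N$ is the one-sided form of the square
problem at rank one.

\end{document}
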